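# The regularity threshold for uniqueness in the Vlasov–Poisson system with a conducting wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Vlasov–Poisson system in a smooth bounded domain, with specular reflection and the homogeneous Dirichlet condition for the potential. We show that the threshold for uniqueness is exactly Lipschitz continuity of the datum. In a convex domain the problem is locally well-posed for Lipschitz data, with no flatness assumption at the grazing set. In every domain, the ball included, some data belonging to $C^\beta$ for all $\beta<1$ have a continuum of continuous, compactly supported solutions.

## 1. Introduction

This paper concerns a collisionless plasma enclosed by a grounded conductor. Let $\Omega\subset\mathbb R^3$ be a bounded domain with $C^\infty$ boundary and outward normal $n$. The particle distribution $f(t,x,v)\ge0$ solves
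$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=-\nabla U,\qquad-\Delta U=\rho=\int f\,dv,\tag{1.1}$$
with the boundary conditions
$$f(t,x,v)=f\big(t,x,v-2(v\cdot n)n\big),\qquad U(t,x)=0\qquad(x\in\partial\Omega).\tag{1.2}$$
The reflection degenerates on the grazing set $\gamma_0=\{x\in\partial\Omega,\ v\cdot n=0\}$.

In the whole space, classical solutions are global [18, 15]. Uniqueness needs no regularity of the datum: Robert [19] proved it for compactly supported weak solutions, and Loeper [16] for solutions with bounded density. Outside this class it can fail. Iacobelli [13] showed this for a forced one-dimensional equation, and Huang, Wu and Xiong [10] for the three-dimensional system.

With a wall, weak solutions exist in great generality [17, 5], but singularities can form at the boundary [7]. Classical solutions were constructed in a half-space by Guo [6], and in convex domains by Hwang and Velázquez [12] and by Hwang, Jung and Velázquez [11]. Cesbron and Iacobelli [2] treated uniformly convex $C^{2,1}$ domains, and Wu [20] recently treated convex $C^3$ domains.

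These classical results require the datum to be flat at $\gamma_0$; in [2] it is constant near $\gamma_0$. For the Vlasov–Maxwell system with specular reflection in a half-space, Cao and Kim [1] obtain local solutions when the derivatives of the datum vanish exponentially at $\gamma_0$. Two questions remain for (1.1)–(1.2): whether the problem is well-posed without flatness, and whether the theorems of Robert and Loeper survive the wall. We answer the first positively for short times, and the second negatively, with matching regularity exponents.

## 2. Main results

A *solution* on $[0,T]$ with datum $f_0$ is a bounded $f\geq0$, vanishing for large $|v|$, such that
$$\int_0^T\!\!\iint f\,(\partial_t\varphi+v\cdot\nabla_x\varphi+E\cdot\nabla_v\varphi)+\iint f_0\,\varphi(0)=0$$
for every $\varphi\in C_c^1([0,T)\times\bar\Omega\times\mathbb R^3)$ satisfying the reflection condition in (1.2). A datum is *admissible* if it is nonnegative, nonzero, continuous and compactly supported in $\bar\Omega\times\mathbb R^3$, and satisfies the reflection condition.

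**Theorem 2.1.** *Let $\Omega$ be convex and let $f_0$ be admissible and Lipschitz. There are $T,C>0$ and a solution $f$ on $[0,T]$, locally Lipschitz outside $\gamma_0$, such that every solution $g$, with any datum $g_0$, satisfies*
$$\|g(t)-f(t)\|_{L^1}\le C\|g_0-f_0\|_{L^1}\qquad(t\le T).$$
*In particular, $f$ is the only solution with datum $f_0$.*

**Theorem 2.2.** *Let $\Omega$ be any smooth bounded domain. Let $x_0\in\partial\Omega$, $\beta_0\in(0,1)$ and $\delta_0>0$, and let $0\le f_*\in C_c^\infty(\Omega\times\mathbb R^3)$ be nonzero. There are $T>0$ and an admissible $f_0$ with the following properties.*

1. *$f_0\in C^\beta$ for every $\beta<1$, and $\|f_0-f_*\|_{C^{\beta_0}}\le\delta_0$. Moreover, $f_0$ is smooth outside $\{x_0\}\times\mathbb R^3$, and $f_0=O(\operatorname{dist}(\cdot,\gamma_0)^N)$ for every $N$.*
2. *There is a continuum of solutions on $[0,T]$ with datum $f_0$. Each is continuous and is transported by its own volume-preserving characteristic flow. No two coincide on any interval $[0,t]$, $t>0$.*

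Theorem 2.1 is local in time. We do not know whether uniqueness persists for all times without flatness.

The reason for the threshold is as follows. The field pulls particles towards the wall, and a particle with normal velocity $\epsilon$ bounces with period of order $\epsilon$. Neighbouring bouncing particles separate at a rate governed by the *second* time derivative of their normal acceleration. Under the Dirichlet condition, this acceleration is one derivative smoother than $\rho$. Tangential and time derivatives of $\rho$ therefore control the separation, up to a logarithm, and we show that they stay bounded. With any less regularity, fast particles can deliver pulses in resonance with the bounces, and these amplify separations enormously.

To prove Theorem 2.2 we chain infinitely many such amplifiers, accumulating at $t=0$. The general architecture is also that of [10]: fast beams amplify slow packets, a fixed point retains the amplified trajectories, and dipole fields carry the perturbation between scales, with targets obtained by dividing by the gains. In [10] the amplification needs unbounded densities; here the wall produces it. The underlying dynamics are those of the bouncing ball and the standard map [9, 3]. Derivatives of specular trajectories near $\gamma_0$ were estimated by other means in [8, 1].

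Section 3 introduces action–angle variables near the grazing set. Section 4 proves Theorem 2.1. Section 5 constructs the datum of Theorem 2.2, and Section 6 constructs its solutions.

## 3. Trajectories near the wall

We write $y(x)=\operatorname{dist}(x,\partial\Omega)$ and $\omega(s)=s\log(3+1/s)$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds up to constants.

### 3.1. The Green function

The Dirichlet Green function $G$ and the Poisson kernel $\mathcal P(x,z)=\partial_yG(x,z)$, $x\in\partial\Omega$, satisfy [14, 4, 21]
$$|\nabla_x^i\nabla_z^jG(x,z)|\lesssim|x-z|^{-1-i-j},\qquad\mathcal P(x,z)\asymp y(z)|x-z|^{-3}.\tag{3.1}$$
Hence the field of a bounded density $\rho$ is $O(\|\rho\|_\infty)$ and has modulus of continuity $C\|\rho\|_\infty\omega$. We write $W_\infty(\rho,\tilde\rho)\le R$ if the two densities have equal mass and admit a coupling that moves no point by more than $R$.

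**Lemma 3.1.** *Let $\rho,\tilde\rho$ have mass $m$, with $W_\infty(\rho,\tilde\rho)\le R$, and let $V$ be the potential of $\tilde\rho-\rho$. Then $|\nabla V|\lesssim(\|\rho\|_\infty+\|\tilde\rho\|_\infty)\,\omega(R)$. At distance $s$ from both supports, $|\nabla^iV|\lesssim mRs^{-2-i}$ for $i=1,2$.*

*Proof.* With $s=\min(|x-z|,|x-\tilde z|)$, (3.1) gives
$$|\nabla_x^iG(x,z)-\nabla_x^iG(x,\tilde z)|\lesssim\min(|z-\tilde z|s^{-2-i},s^{-1-i}).$$
Integrate against the coupling. ∎

### 3.2. Boundary coordinates

Near the wall we use $y$ and local coordinates $q\in\mathbb R^2$ of the nearest boundary point. The conjugate momenta are $\eta$ and $p$. Put $\zeta=(q,p)$ and $\alpha=(\eta^2+y)^{1/2}$. The kinetic energy is $\eta^2/2+H(\zeta,y)$, with $H$ smooth and quadratic in $p$. Trajectories solve
$$\dot\zeta=\mathcal H:=(\partial_pH,-\partial_qH-\partial_qU),\qquad\dot y=\eta,\qquad\dot\eta=-A,\qquad A:=\partial_yH+\partial_yU,\tag{3.2}$$
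and $\eta$ changes sign at $y=0$. Since $U=0$ on the wall, $\mathcal H|_{y=0}$ generates the geodesic flow of $\partial\Omega$. If $\Omega$ is convex, then $\partial_yH|_{y=0}\ge0$.

All our fields are continuous and log-Lipschitz in $x$. A trajectory with finitely many reflections, all transversal, is then unique, and it depends continuously on its initial point and on the field. The flow of such trajectories preserves volume.

Suppose two trajectories approach the wall with $|\eta|\ge\varkappa$ throughout. We *unfold* them by replacing $(y,\eta)$ with $(-y,-\eta)$ after the reflection. The only discontinuity in the unfolded equations is a factor $\operatorname{sgn}y$ in front of $A$, and
$$|\{t:\operatorname{sgn}y\ne\operatorname{sgn}\tilde y\}|\le2\varkappa^{-1}\sup|\tilde y-y|.\tag{3.3}$$

### 3.3. Action–angle variables

Let $a\in C^{1,1}([0,T])$ satisfy $a\asymp1$ and $|\dot a|\lesssim1$. Put $\lambda=a^{1/3}$, and let $S(\phi)=1-2(\phi-\lfloor\phi\rfloor)$. We combine the Liouville–Green transformation with the action–angle variables of a ball bouncing under unit gravity. Define $w>0$ and $\phi\in\mathbb R/\mathbb Z$ by
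$$P:=\frac\eta\lambda+\frac{\dot\lambda y}{\lambda^2}=wS(\phi),\qquad w^2=P^2+2\lambda y,\qquad\text{so that}\quad y=\frac{w^2(1-S(\phi)^2)}{2\lambda}.\tag{3.4}$$
For small $\alpha$ we have $w\asymp\alpha$ and $dx\,dv=2w^2\,d\zeta\,dw\,d\phi$. Both $w$ and $\phi$ are continuous across reflections, which occur at $\phi\in\mathbb Z$. Along a trajectory we lift $\phi$ to $\mathbb R$.

From (3.2), $\frac d{dt}(\lambda y)=\lambda^2P$ and $\dot P=-\lambda^2(1+r)$, with $r$ as below. Therefore
$$\dot w=-\lambda^2rS(\phi),\qquad\dot\phi=\frac{\lambda^2}{2w}\Big(1+r\big(1-S(\phi)^2\big)\Big),\qquad r=\frac{A-a}a-\frac y{\lambda^2}\frac d{dt}\Big(\frac{\dot\lambda}{\lambda^2}\Big).\tag{3.5}$$

Consider two solutions of (3.5) with $w\asymp\tilde w\asymp\epsilon\ll1$ and $|r|\lesssim\epsilon^{3/2}$. Set
$$u=\epsilon^2(\tilde\phi-\phi),\qquad b=\tilde w-w,\qquad\iota=\lfloor\tilde\phi\rfloor-\lfloor\phi\rfloor.$$

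**Lemma 3.2.** *If $\tilde\lambda=\lambda$, then*
$$\dot u=-\frac{\lambda^2\epsilon^2}{2w\tilde w}\,b+O\big(\epsilon^{1/2}(|u|+|b|)+\epsilon|\tilde r-r|\big),\tag{3.6}$$
$$\dot b=2\lambda^2r\,(\epsilon^{-2}u-\iota)-\lambda^2S(\tilde\phi)(\tilde r-r).\tag{3.7}$$
*If $\tilde\lambda\ne\lambda$ and $|\tilde r|\lesssim\epsilon^{3/2}$, both identities hold with an extra error $O(\epsilon|\tilde\lambda-\lambda|)$. On every interval $I$,*
$$\int_I|\iota|\,dt\lesssim(|I|+\epsilon)\,\epsilon^{-2}\sup_I|u|.\tag{3.8}$$

*Proof.* Subtract the equations. Use that $S^2$ is Lipschitz and that $S(\tilde\phi)-S(\phi)=-2(\tilde\phi-\phi)+2\iota$.

For (3.8), let $\vartheta=\sup_I|\tilde\phi-\phi|$. If $\vartheta\ge1$, then $|\iota|\le2\vartheta$. Otherwise $|\iota|\le1$, and $\iota\neq0$ only where $\operatorname{dist}(\phi,\mathbb Z)\le\vartheta$. Since $\dot\phi\asymp1/\epsilon$, this set has measure $\lesssim(|I|+\epsilon)\vartheta$. ∎

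**Lemma 3.3.** *In the setting of Lemma 3.2, let $e\ge0$ be absolutely continuous and put $\delta=|u|+|b|+e$. Suppose that on $I$, for a constant $\mathsf L\ge1$ and functions $L,F\geq0$,*
$$|r|\lesssim\mathsf L\epsilon^2,\qquad|\tilde r-r|+|\dot e|+\epsilon|\tilde\lambda-\lambda|\lesssim L\delta+F.$$
*If $\mathsf L(|I|+\epsilon)+\int_IL$ is below a small constant, then $\sup_I\delta\lesssim\delta(t_0)+\int_IF$ for every $t_0\in I$.*

*Proof.* Integrating (3.6) and (3.7), and using (3.8), gives
$$\sup_I\delta\le\delta(t_0)+C\Big(\mathsf L(|I|+\epsilon)+\int_IL\Big)\sup_I\delta+C\int_IF.$$
Absorb the middle term. ∎

## 4. Lipschitz data

Let $\Omega$ and $f_0$ be as in Theorem 2.1, with $f_0=0$ for $|v|\ge Q-1$. Fix a finite atlas on a collar $\{y<y_0\}$. Let $\mathcal F$ be the set of continuous $\rho$ on $[0,T]\times\bar\Omega$ that have the mass of $f_0$ at each time, satisfy $0\le\rho\le|B_Q|\|f_0\|_\infty$, and obey
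$$\begin{gathered}|\partial_t\rho|+|\partial_q\rho|+y^{5/8}|\partial_y\rho|\le M\ \ (y<y_0),\qquad|\nabla_{t,x}\rho|\le M\ \ (y>y_0/2),\\ \Big|\frac{d^2}{dt^2}\int\varphi\rho\,dx\Big|\le M\|\nabla\varphi\|_{L^1}\quad\text{for all }\varphi\in C^\infty(\bar\Omega).\end{gathered}\tag{4.1}$$
This set is convex and compact for uniform convergence. For large $M$ it contains the constant function $t\mapsto\int f_0\,dv$.

The fields of its elements are bounded independently of $M$. For small $T$, the speeds issued from $\operatorname{supp}f_0$ therefore stay below $Q$, and we only consider bounded velocities. Constants in this section may depend on $M$ unless stated otherwise, but never on $T$.

### 4.1. Regularity of the field

**Lemma 4.1.** *Let $\rho\in\mathcal F$, with potential $U$, and put $B=\partial_yU|_{y=0}$. Then $B\asymp1$ and $|\nabla^2U|\lesssim1$. The functions $\nabla\partial_tU$ and, near the wall, $\nabla\partial_qU$ are bounded and have modulus $C\omega$ in $x$. Finally, $\nabla_{t,q}B$ has modulus $C\omega$ in $(t,q)$.*

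*Proof.* By (3.1), $B\gtrsim\int y\rho$. This is bounded below because $\rho$ is bounded and has fixed mass. By (4.1), $\rho(t)$ is bounded in $C^{3/8}$, so Schauder theory bounds $\nabla^2U$.

Let $\mathsf X$ be $\partial_{q_i}$ multiplied by a cutoff. Both $\partial_tU$ and $\mathsf XU$ vanish on the wall. They have bounded Laplacians, since $-\Delta\mathsf XU=\mathsf X\rho-[\Delta,\mathsf X]U$. This gives the moduli in $x$.

For a time increment $s$, split the kernel in $\partial_tB=\int\mathcal P\,\partial_t\rho$ by a smooth cutoff at distance $s$ from the pole. The near part contributes $O(s)$. The far part has a gradient of $L^1$ norm $O(\log(3+1/s))$, so by (4.1) its contribution varies by $O(\omega(s))$.

It remains to treat $\partial_qB$ in time. The mixed second difference of $B$ in $t$ and $q_i$, with step $s$, is $O(s\omega(s))$ by the modulus of $\partial_tB$ in $q$. It also equals $s[\partial_{q_i}B(t+s)-\partial_{q_i}B(t)]+O(s\omega(s))$. ∎

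### 4.2. Derivative estimates

**Proposition 4.2.** *There is $C_*$, independent of $M$, such that the following holds for $T\le T(M)$ and $\rho\in\mathcal F$. Trajectories starting outside $\gamma_0$ have finitely many reflections, all transversal. The function $f$ obtained by transporting $f_0$ satisfies $|\nabla_{t,x,v}f|\le C_*$ for $y>y_0/2$, and*
$$|\partial_tf|+|\partial_\zeta f|+\alpha|\partial_\eta f|+\alpha^2|\partial_yf|\le C_*\alpha^{-1/4}\qquad(y<y_0).\tag{4.2}$$

*Proof.* We choose $\epsilon_0=\epsilon_0(M)$ small, and then $T$ small. In particular, each trajectory near the wall stays in one chart.

*Step 1: a velocity lemma.* Consider a trajectory with $\alpha=\epsilon\le\epsilon_0$ at time $t_1$, and put $\mathsf L=\log(1/\epsilon)$. By Whitney's theorem, extend $B$ to all times, keeping the modulus $C\omega$ of its gradient. Mollify it in $(t,q)$ at scale $\epsilon$ with an even kernel. The result $B^\epsilon$ satisfies
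$$|B-B^\epsilon|+\epsilon|\nabla(B-B^\epsilon)|+\epsilon^2|\nabla^2B^\epsilon|+\epsilon^3|\nabla^3B^\epsilon|\lesssim\epsilon^2\mathsf L.\tag{4.3}$$
Let $\bar\zeta=(\bar q,\bar p)$ be the geodesic with $\bar\zeta(t_1)=\zeta(t_1)$. Set
$$\xi=\zeta-\bar\zeta,\qquad a(t)=B^\epsilon(t,\bar q)+\partial_yH(\bar\zeta,0).$$
Convexity gives $a\asymp1$, and (4.3) gives $|\dot a|\lesssim1$ and $|\ddot a|\lesssim\mathsf L$. Moreover,
$$\begin{aligned}\dot\xi&=\mathcal H(t,\bar\zeta+\xi,y)-\mathcal H(t,\bar\zeta,0),\\ A-a&=\big[A(t,\bar\zeta+\xi,y)-A(t,\bar\zeta,0)\big]+(B-B^\epsilon)(t,\bar q).\end{aligned}\tag{4.4}$$
Thus $|\dot\xi|\lesssim|\xi|+y$ and $|r|\lesssim|\xi|+\mathsf L(y+\epsilon^2)$. As long as $w\asymp\epsilon$, we obtain
$$|\xi|+y\lesssim\epsilon^2,\qquad|r|\lesssim\mathsf L\epsilon^2,\qquad w=w(t_1)+O(\mathsf L\epsilon^2).$$
By continuity these bounds hold on $[0,T]$. This proves the assertion on reflections.

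*Step 2: the region $\alpha\le\epsilon_0$.* Take a second trajectory that passes through a very close point at time $t_1+s$, with $s\ge0$. Give it its own geodesic and its own coefficient $\tilde a$, built with the same $B^\epsilon$. Compare it at time $t+s$ with the first trajectory at time $t\in[0,t_1]$, and write $\Delta$ for differences. Put
$$e_0=s+|\Delta\zeta(t_1)|,\qquad e=|\Delta\xi|.$$

The geodesic flow is smooth, so (4.3) gives
$$|\Delta\bar\zeta|+|\Delta a|\lesssim e_0,\qquad|\Delta\dot a|\lesssim\mathsf Le_0,\qquad|\Delta\ddot a|\lesssim\mathsf Le_0/\epsilon.$$
By (3.4), $|\Delta y|\lesssim|u|+\epsilon|b|+\epsilon^2e_0$.

Regard the increments of $\mathcal H$ and $A$ in (4.4) as functions of $(t,\bar\zeta,\xi,y)$. By Lemma 4.1 they are Lipschitz in $(\xi,y)$, and their derivatives in $(t,\bar\zeta)$ are $O(\omega(\epsilon^2))$. Also, $\nabla(B-B^\epsilon)=O(\epsilon\mathsf L)$. Inserting these bounds in the formula for $r$ gives
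$$|\Delta r|+|\dot e|+\epsilon|\Delta\lambda|\lesssim\mathsf L\delta+\epsilon\mathsf Le_0.$$

At time $t_1$ we have $e=0$, and (3.4) gives
$$\delta(t_1)\lesssim\delta_1:=\epsilon e_0+|\Delta\eta(t_1)|+\epsilon^{-1}|\Delta y(t_1)|.$$
Apply Lemma 3.3 on $O(1+T\mathsf L)$ intervals of length at most $c/\mathsf L$. This yields $\delta(0)\lesssim\mathsf L\epsilon^{-CT}\delta_1$.

In the variables (3.4), the reflection condition makes $f_0$ continuous and periodic in $\phi$. Its Lipschitz constants are $O(\epsilon)$ in $\phi$, $O(\epsilon^2)$ in $\dot\lambda$, and $O(1)$ in $(\zeta,w,\lambda)$. Also, $f_0$ changes by $O(s)$ along the second trajectory between times $0$ and $s$. Therefore
$$|\Delta f|\lesssim e_0+\epsilon^{-1}\delta(0)\lesssim\mathsf L\epsilon^{-CT}\big(e_0+\epsilon^{-1}|\Delta\eta(t_1)|+\epsilon^{-2}|\Delta y(t_1)|\big).$$
For $CT\le1/8$ and $\epsilon_0$ small, this proves (4.2) with constant $1$ in the region $\alpha\le\epsilon_0$.

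*Step 3: the remaining region.* Let $T\ll\epsilon_0^2$, and take a point with $\alpha\ge\epsilon_0$ or $y>y_0/2$. If its trajectory does not meet the wall, the flow has Lipschitz constant at most $2$ there.

Otherwise $y\lesssim T$, so $|\eta|\asymp\alpha$ throughout and there is one reflection. Unfold it, and let $\Delta$ denote the distance between two nearby unfolded trajectories. By (3.3),
$$\sup\Delta\le\Delta(t_1)+C_MT\sup\Delta+C\alpha^{-1}\big(|\Delta y(t_1)|+T\sup\Delta\big),$$
where $C$ does not depend on $M$. For small $T$ the terms containing $\sup\Delta$ are absorbed.

The unfolded datum is Lipschitz. Hence $|\partial_\zeta f|+|\partial_\eta f|+\alpha|\partial_yf|$ is bounded independently of $M$. The Vlasov equation then bounds $\partial_tf$ in the same way. ∎

### 4.3. Proof of Theorem 2.1

*Existence.* On bounded velocities,
$$\int\alpha^{-1/4}d\eta\lesssim1,\qquad\int\alpha^{-5/4}d\eta\lesssim y^{-1/8},\qquad\int\alpha^{-9/4}d\eta\lesssim y^{-5/8}.$$
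Moreover, $\frac{d^2}{dt^2}\iint\varphi f=\iint v\cdot\nabla\varphi\,\partial_tf$. By Proposition 4.2, $\int f\,dv$ satisfies (4.1) with a constant independent of $M$. Take $M$ larger than this constant, and then $T\le T(M)$.

The map $\rho\mapsto\int f\,dv$ now sends $\mathcal F$ into itself. It is continuous because trajectories depend continuously on the field. Schauder's theorem gives a solution $f$, and (4.2) shows that $\nabla_vf\in L^\infty_tL^4_xL^1_v$.

*Stability.* We use the $L^1$ argument of [15, 2], together with Mischler's trace theorem [17]. That theorem states that, for a field in $L^1_tW^{1,1}_x$, a bounded distributional solution of the Vlasov equation with an integrable source has a boundary trace. Moreover, Green's formula holds for Lipschitz functions of the solution.

It applies to $g-f$, which solves the Vlasov equation with field $E_g\in L^\infty_tW^{1,2}_x$ and source $(E_f-E_g)\cdot\nabla_vf$. The weak formulation makes the trace specular, so the boundary term for $|g-f|$ vanishes. By (3.1),
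$$\frac d{dt}\|g-f\|_{L^1}\le\|E_g-E_f\|_{L^{4/3}}\|\nabla_vf\|_{L^4_xL^1_v}\le C\|g-f\|_{L^1}.$$
Grönwall's lemma concludes the proof. ∎

## 5. An unstable solution

From now on, constants depend only on $\Omega$, $x_0$ and $f_*$. We take $k_0$ large and use one *stage* for each $k\ge k_0$.

### 5.1. Scales and geometry

Set
$$\begin{gathered}\tau_k=2^{-k},\qquad\epsilon_k=2^{-k^2},\qquad J_k=\lfloor k^{3/2}\rfloor,\qquad T=4\tau_{k_0},\\ \ell_k=\epsilon_k\tau_k,\qquad d_k=\epsilon_k^{7/4},\qquad\mu_k=\epsilon_k\tau_k^{-7},\qquad\nu_k=\epsilon_k^{-12}\tau_k^{J_k}.\end{gathered}$$
We drop the index when the stage is fixed. The quantities $\tau$, $C^J$, $J^J$ and $\epsilon_{k+1}/\epsilon_k$ are all $\epsilon^{o(1)}$. In contrast, $\tau^J$ and $\nu$ are smaller than any power of $\epsilon$, and $2^{-k^3}$ is smaller than any power of $\tau^J$.

Take for $q$ Fermi coordinates along a geodesic of $\partial\Omega$ through $x_0$, so that $2H|_{y=0}=(1+O(q_2^2))p_1^2+p_2^2$. Let $\zeta_k=(q_k,p_k)$ be the geodesic with $q_k(0)=(-2\tau^2,d)$ and $p_k(0)=(3\tau,0)$. Let $\gamma_k(t)\in\partial\Omega$ be its position. Hamilton's equations give
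$$q_k(t)=\big(t^2+(t-\tau)(2\tau-t),\ d\big)+O(\tau^2d).$$
Comparing these expressions, we find for $j\ne k$ that
$$|\gamma_j-\gamma_k|\gtrsim\max(d_j,d_k),\qquad|\gamma_k(t)-\gamma_{k+1}(t)|\asymp d_k+\tau_k|t-\tau_k|,\tag{5.1}$$
$$|\gamma_j(t)-\gamma_k(t)|\ge\max(\tau_j,\tau_k)^3\qquad\text{if }\ \tau_k+\tau_k/k^2\le t\le2\tau_k-\tau_k/k^2.\tag{5.2}$$
For (5.2), note that on this interval the main terms of the first coordinates differ by $(t-\tau_k)(2\tau_k-t)+|t-\tau_j||t-2\tau_j|$.

The *tube* $\mathcal T_k(t)$ is the part of $\bar\Omega$ within distance $k\epsilon_k^2$ of $\gamma_k(t)$.

### 5.2. The fixed point

A *state* is a family of nonnegative densities on $[0,T]\times\Omega$. It consists of a background $\rho^0$, drivers $\rho_k^{\rm d}$ and packets $\rho_k^{\rm p}$, subject to the following conditions.

- **(K1)** $\rho^0$ has the mass of $f_*$, is bounded by $C_0$, and is supported in $\{y\ge c_0\}$. Also, $\rho_k^{\rm d}\le k\mu_k$ and $\rho_k^{\rm p}\le k\nu_k$.
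- **(K2)** $\rho^{\rm p}_k(t)$ is supported in $\mathcal T_k(t)$. The support of $\rho_k^{\rm d}(t)$ is at distance at least $\ell_k/2$ from $\gamma_k(t)$, and at least $\max(\tau_j,\tau_k)^4$ from $\gamma_j(t)$ for $j\ne k$. Moreover, $\int\rho_k^{\rm d}|x-\gamma_k|^{-2}dx\le\epsilon_k^{3/2}$.
- **(K3)** For $\varphi\in C^2([0,T]\times\bar\Omega)$, the integrals of $\varphi$ against $\rho^0$, $\rho_k^{\rm d}$ and $\rho_k^{\rm p}$ have $C^{1,1}([0,T])$ norms at most $\|\varphi\|_{C^2}$ times $C_1$, $k\mu_k$ and $k\nu_k$ respectively.

Here $2c_0$ is the distance from the support of $f_*$ to the wall. The constant $C_0$, and then $C_1$, are large.

The states form a nonempty convex set $\mathcal K$. It is compact for componentwise weak convergence, uniform in time, and this convergence implies uniform convergence of the fields.

Let $U$ be the potential of the sum of the components, and let $U_k^{\rm d},U_k^{\rm p}$ be the potentials of $\rho_k^{\rm d},\rho_k^{\rm p}$. At stage $k$ we use the variables (3.4) with
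$$a(t)=\partial_yH(\zeta_k,0)+\partial_y(U-U_k^{\rm d}-U_k^{\rm p})(t,\gamma_k).$$
For every state,
$$a\asymp1,\qquad|\dot a|+|\ddot a|\lesssim1,\qquad|\nabla^2(U-U_k^{\rm p})|\lesssim1\ \text{ on }\mathcal T_k,\qquad|\nabla U_k^{\rm p}|\le\epsilon^2.\tag{5.3}$$

Indeed, by (3.1) the background contributes at least a positive constant to $a$. The other components contribute nonnegatively, and $\partial_yH=O(\tau^2)$. For the time derivatives, apply (K3) to $\mathcal P(\gamma_k(t),\cdot)$, cut off away from its pole. Stage $j\neq k$ contributes $O(j\mu_j\tau_j^{-16}+j\nu_jd_j^{-4})$, which is summable. Finally, driver $j$ contributes $O(j\mu_j\log(1/\ell_j))$ to the Hessian, and packet $j\neq k$ contributes $O(j\nu_j\log(1/d_j))$.

**Lemma 5.1.** *In the field of any state, suppose that $|\zeta-\zeta_k|\lesssim\epsilon^2$ and $\alpha\asymp\epsilon$ at one time. Then the same holds on $[0,T]$, and*
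$$r=r^{\rm d}(t)+O(\epsilon^2),\qquad r^{\rm d}:=a^{-1}\partial_yU_k^{\rm d}(t,\gamma_k)\in[0,C\epsilon^{3/2}].$$

*Proof.* The bound on $r^{\rm d}$ follows from (3.1) and (K2). Put $\xi=\zeta-\zeta_k$. While the trajectory is in the tube and $|\xi|\le k\epsilon^2$, (5.3) gives
$$|\dot\xi|+|r-r^{\rm d}|\lesssim|\xi|+y+\epsilon^2.$$
Hence $|\dot w|\lesssim\epsilon^{3/2}$, so that $w\asymp\epsilon$ and $y\lesssim\epsilon^2$. Grönwall's lemma gives $|\xi|\lesssim\epsilon^2$, which closes the continuity argument. ∎

We call such trajectories *confined*. We now associate a datum with each state.

*Bursts and pulses.* Put
$$h=\frac\tau{J+1},\qquad\theta_j=\tau+jh\quad(0\le j\le J+1),\qquad\Phi(t)=\int_0^t\frac{\lambda^2}{2\epsilon},\qquad\mathsf n=\frac{\tau^3}\epsilon.$$
For $1\le j\le J$, the *burst* $I_j=[\theta_j,\theta_j^+]$ is defined by $\Phi(\theta_j^+)=\Phi(\theta_j)+3\mathsf n$. Its length is $\asymp\tau^3$. Its *pulses* are the times $s$ with $\Phi(s)=\Phi(\theta_j)+i$, for integers $\mathsf n\le i<2\mathsf n$. Consecutive pulses of a burst are $\asymp\epsilon$ apart.

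*The driver.* Fix a small $c>0$ and a continuous $0\le\chi\le1$, supported in the ball of radius $c$ of $\mathbb R^6$, with $\chi(0)=1$. For a pulse $s$, set
$$\Theta_s=\big(\ell^{-1}(q-q_k(s))-(0,1),\ \ell^{-1}y-1,\ p,\ \eta+1\big).$$
Pull the *clump* $\mu\chi(\Theta_s)$ back from time $s$ to time $0$ along the flow. Sum over the pulses, and mollify at scale $\ell\tau$ in $(q,y,p,\eta)$. Call the result $f_k^{\rm d}$.

A trajectory is *aimed at $s$* if $|\Theta_s|\le2c$ at time $s$. Since $\omega(z)\lesssim k^2(z+\ell\tau)$, Grönwall's lemma shows that each trajectory from $\operatorname{supp}f_k^{\rm d}$ has $|\Theta_s|\le c+O(\tau)$ at some pulse $s$.

**Lemma 5.2.** *In the field of any state, a trajectory aimed at $s$ has $|\eta|\ge1/2$ and reflects once, during $[s,s+2\ell]$. Its position satisfies $|X-\gamma_k|\asymp\ell+|t-s|$ and the distance conditions of (K2).*

*Proof.* The field is bounded, so $p=O(c+T)$ and $|\eta|=1+O(c+T)$. If $|t-s|\le3\ell$, then $q-q_k(t)=(0,\ell)+O((c+T)\ell)$. Otherwise $y\ge|t-s|/2$. This proves the claims concerning $\gamma_k$.

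For $j\ne k$, (5.2) gives $|X-\gamma_j|\ge\max(\tau_j,\tau_k)^3-C(\ell+|t-s|)$. Also, $|X-\gamma_j|\ge|t-s|/2-2\ell$. Together these give $|X-\gamma_j|\gtrsim\max(\tau_j,\tau_k)^3$. ∎

In particular, distinct clumps have disjoint supports, so $f_k^{\rm d}\le\mu$. Each clump has mass $\asymp\mu\ell^3$.

*The packet.* Let $\mathcal G=[\frac14-\frac1{50},\frac14+\frac1{50}]$. Let $0\le\psi\le1$ be continuous and $1$-periodic, equal to $1$ on $\mathcal G$, and zero at distance at least $\frac1{40}$ from $\frac14+\mathbb Z$. Put $\chi_1(z)=\min(1,(2-z)_+)$. Give a trajectory the weight
$$\nu\,\chi_1\big(\epsilon^{-2}|\zeta(\tau)-\zeta_k(\tau)|\big)\,\chi_1\big(\epsilon^{-2}\tau^2|w(\tau)-\epsilon|\big)\prod_{j=0}^{J+1}\psi(\phi(\theta_j)).\tag{5.4}$$
The first two cutoffs select confined trajectories. Regard (5.4) as a function of the initial values of $(\zeta,w,\phi)$, and mollify it at scale $\epsilon^5\tau^J$, periodically in $\phi$. Call the result $f_k^{\rm p}$. It is smooth on $\bar\Omega\times\mathbb R^3$ and satisfies the reflection condition. Its trajectories are confined.

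**Proposition 5.3.** *There is a state whose components are the densities obtained by transporting $f_*$, $f_k^{\rm d}$ and $f_k^{\rm p}$ with its own field.*

*Proof.* We check that the transported densities form a state. For small $T$, (K1) follows from the bound on the field. Condition (K2) follows from Lemmas 5.1 and 5.2, together with
$$\sum_s\mu\ell^3(\ell+|t-s|)^{-2}\lesssim\mu\ell=\epsilon^2\tau^{-6}.$$

For (K3), the first derivative of $\int\varphi\rho$ is the integral of $(\partial_t\varphi+\dot X\cdot\nabla\varphi)(t,X)$ against the datum. Over a time $s$, the integrand changes by $O(s\|\varphi\|_{C^2})$ unless the trajectory reflects. The reflecting trajectories lie within $O(s)$ of the wall, so their mass is $O(s)$ times the supremum of the datum. This gives (K3).

If states converge, then their fields converge uniformly and each coefficient $a$ converges in $C^1$. The pulses, trajectories, data and transported densities then converge as well. The Schauder–Tychonoff theorem gives a fixed point. ∎

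We fix this state $\boldsymbol\rho$, with potential $U$. From now on $a$, the pulses and the variables $(w,\phi)$ refer to it. Our datum is
$$f_0=f_*+\sum_k(f_k^{\rm d}+f_k^{\rm p}).$$

### 5.3. Amplification

By (3.1) and Lemma 5.2, the clump of the pulse $s$ contributes $O(\mu\ell^3(\ell+|t-s|)^{-2})$ to $r^{\rm d}$. For $|t-s|\le\ell/10$ it contributes at least a constant times $\mu\ell$. Summing over the pulses gives
$$\kappa_j:=\int_{I_j}r^{\rm d}\,dt\asymp\mathsf n\mu\ell^2=\epsilon^2\tau^{-2}.\tag{5.5}$$
The same sum shows that $r^{\rm d}\lesssim\epsilon^2$ outside the bursts, and that $r^{\rm d}\lesssim\epsilon^2\tau^{-4}$ at distance $\gtrsim\epsilon$ from all pulses.

It follows from (3.5) that the condition
$$w=\epsilon+O(J\epsilon^2\tau^{-2})\tag{5.6}$$
is preserved along confined trajectories. It holds for the packet. Under (5.6), $\dot\phi-\dot\Phi=O(J\tau^{-2})$, so
$$\phi-\Phi\ \text{ varies by }O(J\tau)\text{ on each burst.}\tag{5.7}$$

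We call a trajectory *in phase at $\theta_j$* if $\phi(\theta_j)$ is within $\frac1{20}$ of $\frac14+\mathbb Z$. For $1\le j\le J$, (5.7) then keeps it within $\frac1{16}$ of this set at all pulses of $I_j$. Its bounces avoid the pulses, and so
$$|r|\lesssim\epsilon^2\tau^{-4}\quad\text{on }\{t\in I_j:\operatorname{dist}(\phi,\mathbb Z)\le\tfrac18\}.\tag{5.8}$$

Now let $Z$ be a confined trajectory for $U$. Let $\tilde Z$ be a confined trajectory for a state with potential $U+V$. Denote their positions by $X$ and $\tilde X$, and put
$$e=|\tilde\zeta-\zeta|,\qquad\delta=|u|+|b|+e,\qquad\delta'=|u|+\epsilon|b|+e,\qquad D=|b|+\tau^{-2}(|u|+e).$$
Then $|\tilde X-X|\lesssim\delta'$, and (5.3) gives
$$\begin{aligned}\tilde r-r&=a^{-1}\partial_yV(t,\tilde X)+O\big(\delta'+k\nu\,\omega(\delta')\big),\\|\dot e|&\lesssim|\partial_qV(t,\tilde X)|+\delta'+k\nu\,\omega(\delta').\end{aligned}\tag{5.9}$$

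Let $\theta_0^+$ be any time in $[\tau,\tau+\tau^3]$, and let $\theta_{J+1}^+=2\tau+\tau^3$. For the next lemma, assume that both trajectories satisfy (5.6) on $[\theta_0^+,\theta_{J+1}^+]$, and that on this interval
$$|\tilde r-r|+|\dot e|\lesssim\delta'+F.\tag{5.10}$$
When $V=0$, (5.10) holds on all of $[0,T]$ with $F=2^{-k^4}$, because $k\nu\,\omega(z)\lesssim z+2^{-k^4}$. Define
$$\lambda_0=\lambda(0),\qquad K_j=\lambda_0^4h\kappa_j\epsilon^{-2}\asymp\frac1{J\tau},\qquad b_j=b(\theta_j^+),\qquad\Xi_j=D(\theta_{j-1}^+)+\tau^{-2}\int_{\theta_{j-1}^+}^{\theta_j^+}F.$$

**Lemma 5.4.**

*(i) Let $1\le j\le J+1$. On $[\theta_{j-1}^+,\theta_j]$, and up to $\theta_{J+1}^+$ if $j=J+1$,*
$$b=b_{j-1}+O(\tau^2\Xi_j),\qquad e=O(\tau^2\Xi_j),\qquad u=-\tfrac12\lambda_0^2(t-\theta_{j-1})b_{j-1}+O(\tau^2\Xi_j).$$

*(ii) Let $j\le J$, and let $Z$ be in phase at $\theta_j$. Then $D\lesssim K_j|b_{j-1}|+\Xi_j$ on $[\theta_{j-1}^+,\theta_j^+]$. If also $|\tilde\phi-\phi|\le\frac18$ on $I_j$, then $b_j=-K_jb_{j-1}+O(\Xi_j)$.*

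*(iii) Let $0\le j\le J$. Suppose that $D(\theta_0^+)\le2|b_0|$, and that both hypotheses of (ii) hold at steps $1,\dots,j$. Suppose also that $\tau^{-2}\int_{\theta_{i-1}^+}^{\theta_i^+}F\le K_1\cdots K_{i-1}|b_0|$ for $i\le j+1$. Then*
$$b_j=(-1)^jK_1\cdots K_j\,b_0\,\big(1+O(\tau^{1/2})\big),\qquad\Xi_{j+1}\lesssim|b_j|.$$

*Proof.* Write $\Xi=\Xi_j$. Throughout, $\lambda=\lambda_0+O(\tau)$ and $\epsilon^2/(w\tilde w)=1+O(\epsilon^{1/2})$.

(i) Here $|r|\lesssim\epsilon^2$, so Lemma 3.3 gives $\delta\lesssim\Xi$. Equation (3.6) improves this to $|u|\lesssim\tau\Xi$. Then (5.10) gives $e\lesssim\tau^2\Xi$, and (3.7)–(3.8) give the formula for $b$. Inserting that formula in (3.6) gives the formula for $u$.

(ii) Let $M_u=\sup_{I_j}(|u|+e)$ and $M_b=\sup_{I_j}|b|$. If $|\tilde\phi-\phi|\le\frac18$ on $I_j$, then (5.8) holds wherever $\iota\ne0$. So (3.8) gives
$$\int_{I_j}|r\iota|\lesssim\tau^{-1}M_u.\tag{5.11}$$
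Otherwise $|\iota|\lesssim\epsilon^{-2}M_u$, and by (5.5) this integral is $O(\tau^{-2}M_u)$. In both cases, (3.6), (3.7) and (i) yield
$$M_b\lesssim\Xi+\tau^{-2}M_u,\qquad M_u\lesssim h|b_{j-1}|+\tau^2\Xi+\tau^3(M_b+M_u).$$
Absorbing the last term proves the bound on $D$.

In particular, $M_u\lesssim\tau\Xi$ and $M_b\lesssim\Xi/\tau$. Hence $u$ varies by $O(\tau^2\Xi)$ on $I_j$. Integrating (3.7) and using (5.11) and (i), we find
$$b_j=b_{j-1}+2\lambda_0^2\epsilon^{-2}\kappa_j\,u(\theta_j)+O(\Xi)=-K_jb_{j-1}+O(\Xi).$$

(iii) If $\Xi_i\le k|b_{i-1}|$, then (ii) gives
$$b_i=-K_ib_{i-1}\big(1+O(kJ\tau)\big),\qquad D(\theta_i^+)\le C|b_i|,$$
with constants independent of $i$. Hence $\Xi_{i+1}\le(C+2)|b_i|\le k|b_i|$, and the induction continues. The accumulated relative error is $O(kJ^2\tau)$. ∎

### 5.4. The packet

Let $m_k=\iint f_k^{\rm p}$ and $\Lambda_k=K_1\cdots K_J=\tau^{-J}\epsilon^{o(1)}$.

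**Proposition 5.5.** *Every trajectory from $\operatorname{supp}f_k^{\rm p}$ is in phase at $\theta_0,\dots,\theta_{J+1}$. Moreover, $m_k=\tau^J\epsilon^{o(1)}$, so that $m_k\Lambda_k=\epsilon^{o(1)}$.*

*Proof.* We use Lemma 5.4 with $V=0$ and $\theta_0^+=\tau$. As long as $Z$ is in phase, part (ii) gives
$$\Xi_j\le(C/\tau)^{j-1}\big(D(\tau)+2^{-k^3}\big).\tag{5.12}$$

A trajectory from the support starts within $O(\epsilon^5\tau^J)$ of one with positive weight (5.4). By Lemma 3.3 on $[0,\tau]$ and (5.12), their phases differ by at most $\epsilon^2$ up to time $2\tau$. This proves the first claim.

Mollification changes the mass by a bounded factor. The support of (5.4) has volume $O(\epsilon^{12}\tau^{-2})$, which gives the upper bound on $m_k$.

For the lower bound, fix $\zeta(\tau)$ with $|\zeta(\tau)-\zeta_k(\tau)|\le\epsilon^2$, and fix $\phi(\tau)\in\mathcal G$. Let $w(\tau)$ vary in $W_0=[\epsilon-\epsilon^2\tau^{-2},\epsilon+\epsilon^2\tau^{-2}]$. We give $W_0$ level $0$. An interval $W\subset W_0$ has level $j\geq1$ if both of the following hold:

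- for $1\le i\le j$, the continuous map $w(\tau)\mapsto\phi(\theta_i)$ sends $W$ into one integer translate of $\mathcal G$;
- for $i=j$, it sends the two endpoints of $W$ to the two endpoints of that translate.

Compare the trajectories of the endpoints of such an interval. We have $D(\tau)=|b_0|=|W|$. If $j\ge1$, then $|u(\theta_j)|=\epsilon^2/25$, so Lemma 5.4(i) and (5.12) imply
$$|W|\ge\epsilon^{2+o(1)}\tau^j.$$

In particular, $F$ is negligible compared with $|W|$. By (5.7), $|\tilde\phi-\phi|\le\frac18$ on the first $j$ bursts. For $1\le j\le J$, parts (iii) and (i) therefore give $|u(\theta_{j+1})|\asymp K_j|u(\theta_j)|$. For $j=0$, part (i) gives $|u(\theta_1)|\asymp h|W_0|$.

In either case, the values of $\phi(\theta_{j+1})$ at the endpoints differ by $\gtrsim1/(J\tau)$. By the intermediate value theorem, $W$ contains $\gtrsim1/(J\tau)$ disjoint intervals of level $j+1$. The intervals of level $J+1$ thus have total length at least
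$$\big(c'/(J\tau)\big)^{J+1}\epsilon^{2+o(1)}\tau^{J+1}=\epsilon^{2+o(1)}.$$
On them, the weight (5.4) equals $\nu$. Integrating with respect to $2w^2\,d\zeta\,dw\,d\phi$ gives $m_k\ge\nu\epsilon^{12+o(1)}$. ∎

## 6. A continuum of solutions

We keep $f_0$ fixed and look for other self-consistent states near $\boldsymbol\rho$.

### 6.1. Signals

For a state $\tilde{\boldsymbol\rho}$, write its potential as $U+V$, with $V=V_*+\sum_jV_j$. Here $V_j$ is generated by $\tilde\rho_j^{\rm p}-\rho_j^{\rm p}$. The term $V_*$ is generated by $\tilde\rho^*-\rho^*$, where $\rho^*=\rho^0+\sum_j\rho_j^{\rm d}$.

Packet $k+1$ passes packet $k$ during $\mathcal E_k=\{|t-\tau_k|\le\epsilon_k^{3/2}\}$, just after its own last burst. The *signal* received by stage $k$ is the continuous affine functional
$$\Sigma_k(\tilde{\boldsymbol\rho})=\int_{\mathcal E_k}\partial_yV_{k+1}(t,\gamma_k(t))\,dt.$$
For $k>k_0$, define the *gain*
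$$g_k=(-1)^Jh\Lambda_k\iint S(\phi(\tau))S(\phi(2\tau))\,f_k^{\rm p}\ \int_{\mathcal E_{k-1}}\partial_y\mathcal P(\gamma_{k-1},\gamma_k)\,dt,$$
where $\partial_y$ acts on the second variable of $\mathcal P$.

Both values of $S$ lie in $[0.4,0.6]$, by Proposition 5.5. By (3.1) and (5.1), the last integral is $\asymp\tau^{-1}d_{k-1}^{-2}$. Hence
$$|g_k|\asymp h\Lambda_km_k\tau^{-1}d_{k-1}^{-2}=\epsilon_k^{-7/2+o(1)}.\tag{6.1}$$

Fix $\sigma\in[1,2]$, and set $\sigma_{k_0}=\sigma2^{-k_0^3}$ and $\sigma_k=\sigma_{k-1}/g_k$. By (6.1),
$$2^{-2k^3}\le|\sigma_k|\le2^{1-k^3}.$$
Let $\Lambda_k(t)=0$ for $t<\tau_k/2$. For $t\ge\tau_k/2$, let $\Lambda_k(t)$ be the product of the $K_j$, $1\le j\le J$, with $\theta_{j-1}\le t$; an empty product is $1$. Define the nondecreasing functions
$$\Pi_k(t)=m_k|\sigma_k|\Lambda_k(t),\qquad N=\sum_j\epsilon_j^{-13/4}\Pi_j,\qquad R_k(t)=\epsilon_k^{-3}N(t)+k|\sigma_k|\Lambda_k(t).$$
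We have $N\le2^{-k^3/2}$ for $t\le3\tau_k$, and $N\ge2^{-3k^3}$ for $t\ge\tau_k/2$. Thus $L=\log(3+1/N)$ satisfies
$$L(t)\lesssim\log^3(1/t),\qquad\int_0^TL\le T^{1/2},\qquad\omega(z)\le L\,(z+N).\tag{6.2}$$

Let $\mathcal K_\sigma$ be the set of states such that, for all $k$ and $t$,
$$W_\infty(\tilde\rho^*,\rho^*)\le N,\qquad W_\infty(\tilde\rho_k^{\rm p},\rho_k^{\rm p})\le R_k,\qquad\Big|\frac{\Sigma_k(\tilde{\boldsymbol\rho})}{\sigma_k}-1\Big|\le\tau_k^{1/4}.\tag{6.3}$$
This set is convex and compact.

It is also nonempty. For each $k>k_0$, push $\rho_k^{\rm p}$ forward by $y\mapsto(1+z_k\psi_k(t))y$. Here $\psi_k$ is a smooth cutoff at scale $h$, equal to $1$ on $\mathcal E_{k-1}$ and supported in $|t-2\tau|\le h$.

The packet has $y\asymp\epsilon^2$ during $\mathcal E_{k-1}$. The resulting $\Sigma_{k-1}$ therefore has the sign of $z_k$ and size $\asymp|z_k|\epsilon^2m_k\tau^{-1}d_{k-1}^{-2}$. By (6.1) and continuity, it equals $\sigma_{k-1}$ for some $z_k$ with $|z_k|\epsilon^2\lesssim h\Lambda_k|\sigma_k|$. This displacement respects (6.3). It also respects (K1)–(K3), because the bounds on packets there have a spare factor $k$.

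### 6.2. Invariance

**Proposition 6.1.** *Let $\tilde{\boldsymbol\rho}\in\mathcal K_\sigma$. Transporting the components of $f_0$ with its field gives a state in $\mathcal K_\sigma$.*

*Proof.* We compare trajectories $Z$ for $U$ and $\tilde Z$ for $U+V$ with the same initial point. These pairs provide the couplings in (6.3). Recall that $m_j$ is smaller than any power of $\epsilon_j$.

*Step 1: background and drivers.* Lemma 3.1 gives $|\nabla V_*|\lesssim LN$ everywhere. These particles stay at distance $\gtrsim\ell_j$ from every tube $\mathcal T_j$. Hence
$$|\nabla V(t,X)|\lesssim LN+\sum_jm_jR_j\ell_j^{-3}\lesssim LN.$$
Let $\Delta$ be the distance between $Z$ and $\tilde Z$, unfolded in the case of a driver. By (6.2) and (3.3),
$$\sup_{[0,t]}\Delta\lesssim\int_0^tL(\Delta+N)+T\sup_{[0,t]}\Delta.$$
So $\Delta\lesssim T^{1/2}N(t)$, which proves the first condition in (6.3).

At the pulses of stage $k$ we have $N\ll\ell\tau$, so the perturbed driver trajectories are still aimed. The perturbed packet trajectories are confined, by Lemma 5.1. The proof of Proposition 5.3 therefore shows that the new densities form a state.

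*Step 2: the force on packet $k$.* Lemma 3.1 and (5.1) give, on $\mathcal T_k$,
$$|\nabla^iV_j|\lesssim m_jR_j|\gamma_j-\gamma_k|^{-2-i}\quad(j\ne k),\qquad|\nabla V_k|\lesssim k\nu LR_k\lesssim LN+\epsilon|\sigma_k|\Lambda_k(t).\tag{6.4}$$
In the first bound with $i=1$, the part $\epsilon_j^{-3}N$ of $R_j$ contributes $O(N)$ after summation over $j$. The other part contributes at most a constant times
$$j\,\Pi_j\max(d_j,d_k)^{-3}\le k\epsilon^{-2}\,\epsilon_j^{-13/4}\Pi_j.\tag{6.5}$$

Put $F=\sup_{\mathcal T_k}|\nabla V|+LN$. By (5.9) and (6.2),
$$|\tilde r-r|+|\dot e|\lesssim(1+k\nu L)\delta'+F,$$
and $k\nu L\le1$ for $t\ge\tau/2$. Thus Lemma 3.3 applies on every interval outside the bursts, and (5.10) holds. Summing (6.4) and (6.5) gives, for all $t$,
$$\int_0^tF\lesssim k\epsilon^{-2}N(t)+\epsilon|\sigma_k|\Lambda_k(t).\tag{6.6}$$

We need a finer bound for $\tau/2\le t\le\theta_{J+1}^+$. At these times $\Lambda_{k-1}(t)\le1/\tau$ and $\Lambda_{k-2}(t)\le1$, while $\Lambda_j(t)=0$ for $j\le k-3$. Hence (6.1) and Proposition 5.5 give
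$$\sum_{j\le k}\epsilon_j^{-6}\Pi_j\le\epsilon|\sigma_k|\Lambda_k(t),\qquad\Pi_{k+1}\le\epsilon^{7/2-o(1)}|\sigma_k|,\qquad\sum_{j\ge k+2}\epsilon_j^{-13/4}\Pi_j\le\epsilon^3|\sigma_k|.$$
Consequently,
$$N\le\epsilon^{1/4-o(1)}|\sigma_k|\Lambda_k(t),\qquad m_{k+1}R_{k+1}\le\epsilon^{7/2-o(1)}|\sigma_k|\Lambda_k(t).$$
By (6.4) and (6.5), all terms other than $V_{k+1}$ contribute at most $\epsilon^{1/4-o(1)}|\sigma_k|\Lambda_k(t)$ to $\int_0^tF$.

To treat $V_{k+1}$, put $\mathcal D=|\gamma_k-\gamma_{k+1}|$. By (5.1),
$$\int\mathcal D^{-3}\le\epsilon^{-7/2-o(1)},\qquad\int_{[0,T]\setminus\mathcal E_k}\mathcal D^{-3}\le\epsilon^{-3-o(1)},\qquad k\epsilon^2\int\mathcal D^{-4}\le\epsilon^{-13/4-o(1)}.$$
The last integral controls the variation of $\nabla V_{k+1}$ across the tube. The tangential derivatives of $V_{k+1}$ vanish at $\gamma_k$. With $\varsigma(t)=\mathbf 1_{\mathcal E_k}\partial_yV_{k+1}(t,\gamma_k)$, we conclude that on $\mathcal T_k$
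$$\begin{gathered}|\partial_yV-\varsigma|+|\partial_qV|+LN\le F',\\ \int_0^tF'\le\epsilon^{1/4-o(1)}|\sigma_k|\Lambda_k(t),\qquad\int|\varsigma|\le\epsilon^{-o(1)}|\sigma_k|.\end{gathered}\tag{6.7}$$
In particular, $\int_0^{\theta_{J+1}^+}F\le\epsilon^2$. So $\tilde Z$ satisfies (5.6) up to time $\theta_{J+1}^+$.

*Step 3: reception.* For $t<\tau/2$, Lemma 3.3 and (6.6) give $\delta\lesssim k\epsilon^{-2}N$. Hence $|\tilde X-X|\le R_k$ there.

Take $\theta_0^+=\tau+\epsilon^{3/2}$, the end of $\mathcal E_k$. By Lemma 3.3 and (6.7), $\delta\le\epsilon^{1/4-o(1)}|\sigma_k|$ before $\mathcal E_k$, and $\delta\le\epsilon^{-o(1)}|\sigma_k|$ during $\mathcal E_k$. On $\mathcal E_k$, both phases equal $\phi(\tau)+O(\epsilon^{1/2})$. Thus $\iota=0$ and $S(\tilde\phi)=S(\phi(\tau))+O(\epsilon^{1/2})$.

Integrate (3.6), (3.7) and (5.9) over $\mathcal E_k$, using (6.7). This gives $\delta'\le\epsilon^{1/5}|\sigma_k|$ up to time $\theta_0^+$, and
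$$b_0=-\lambda(\tau)^{-1}S(\phi(\tau))\,\Sigma_k(\tilde{\boldsymbol\rho})+O(\epsilon^{1/5}|\sigma_k|).\tag{6.8}$$
By (6.3), $|b_0|\asymp|\sigma_k|$. Hence $D(\theta_0^+)\le2|b_0|$, and $|\tilde X-X|\le R_k$ up to time $\theta_0^+$.

*Step 4: amplification.* We apply Lemma 5.4(iii). Its hypothesis on $F$ follows from (6.7), since
$$\Lambda_k(\theta_i^+)\le\tau^{-2}K_1\cdots K_{i-1}.$$
The trajectory $Z$ is in phase, by Proposition 5.5. The condition $|\tilde\phi-\phi|\le\frac18$ follows at each step from the bound on $D$ in (ii), because $|\sigma_k|\Lambda_k\le\epsilon^{10}$.

We obtain $\delta\lesssim|\sigma_k|\Lambda_k(t)$ on $[\theta_0^+,\theta_{J+1}^+]$. At later times, Lemma 3.3 and (6.6) give
$$\delta\lesssim|\sigma_k|\Lambda_k+k\epsilon^{-2}N.$$
Thus $|\tilde X-X|\le R_k$ at all times. This is the second condition in (6.3).

*Step 5: emission.* Let $k>k_0$ and $t\in\mathcal E_{k-1}$. Parts (i) and (iii) of Lemma 5.4 give
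$$u=-\tfrac12\lambda_0^2hb_J\big(1+O(\tau^{1/2})\big),\qquad e+\epsilon|b|\le\tau^{1/2}|u|.$$
Both phases equal $\phi(2\tau)+O(\epsilon^{1/3})$. By (3.4), $\partial_\phi y=2w^2S/\lambda$. Together with (6.8), this yields
$$\tilde y-y=(-1)^Jh\Lambda_k\,S(\phi(\tau))S(\phi(2\tau))\,\Sigma_k(\tilde{\boldsymbol\rho})\big(1+O(\tau^{1/2})\big).$$

The kernel $\mathcal P(\gamma_{k-1},\cdot)$ vanishes on the wall near $\gamma_k$. By (3.1), its gradient on $\mathcal T_k$ is $\partial_y\mathcal P(\gamma_{k-1},\gamma_k)\,(\nabla y+O(\epsilon^{1/5}))$. Integrate $\mathcal P(\gamma_{k-1},\tilde X)-\mathcal P(\gamma_{k-1},X)$ against $f_k^{\rm p}$ and over $\mathcal E_{k-1}$. All contributions have the same sign, so the new state has signal
$$\Sigma_{k-1}^{\rm new}=g_k\,\Sigma_k(\tilde{\boldsymbol\rho})\big(1+O(\tau_k^{1/2})\big).$$
Since $\sigma_{k-1}=g_k\sigma_k$, we obtain
$$\Big|\frac{\Sigma_{k-1}^{\rm new}}{\sigma_{k-1}}-1\Big|\le\tau_k^{1/4}+C\tau_k^{1/2}\le\tau_{k-1}^{1/4}.$$
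This is the last condition in (6.3). ∎

### 6.3. Proof of Theorem 2.2

*The datum.* The two mollifications give
$$|\nabla f_k^{\rm d}|\lesssim\mu(\ell\tau)^{-1},\qquad|\nabla f_k^{\rm p}|\lesssim\nu\,\epsilon^{-7}\tau^{-J}.$$
Since $f_k^{\rm d}\le\mu$ and $f_k^{\rm p}\le\nu$, interpolation yields
$$\|f_k^{\rm d}\|_{C^\beta}\le\epsilon^{1-\beta-o(1)},\qquad\|f_k^{\rm p}\|_{C^\beta}\lesssim\epsilon^{-19}\tau^{J(1-\beta)}.$$
Both bounds are summable for every $\beta<1$, and the sums tend to $0$ as $k_0\to\infty$.

Stage $k$ is smooth and is supported within $O(\tau_k)$ of $x_0$. The background and the drivers stay at a fixed distance from $\gamma_0$. Packet $k$ is at distance $\gtrsim\epsilon_k^2$ from $\gamma_0$, and it is smaller than any power of $\epsilon_k$. This proves part 1, and $f_0$ is admissible.

*The solutions.* The map of Proposition 6.1 is continuous, as in Proposition 5.3. By the Schauder–Tychonoff theorem it has a fixed point in $\mathcal K_\sigma$, for each $\sigma\in[1,2]$.

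Transporting $f_0$ with the corresponding field gives a solution $f^\sigma$. Every trajectory from the support of a component has finitely many reflections, all transversal. Each transported component is continuous, and their series converges uniformly. Hence $f^\sigma$ is continuous.

Suppose that $f^\sigma=f^{\sigma'}$ on $[0,t]$ for some $t>0$. Then their fields agree on $[0,t]$, and so do their trajectories and their individual components. Their signals $\Sigma_k$ therefore agree for all large $k$. By (6.3), $\Sigma_k/\sigma_k\to1$. Since $\sigma_k$ is a fixed nonzero multiple of $\sigma$, it follows that $\sigma=\sigma'$. ∎
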